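# The Frobenius classes of a random local system on a curve over a finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective curve of genus $g\ge2$ over a fixed finite field. We prove that the Frobenius classes of a random irreducible $\ell$-adic local system of rank $n$ on $X$ follow the Plancherel law whenever $n+g\to\infty$. Once $n$ exceeds an absolute constant, the error is exponentially small in $ng$, uniformly in the curve. For a fixed curve and $n\to\infty$, the Frobenius traces become independent Gaussians, and the central $L$-value satisfies a central limit theorem. The main tool is the Siegel mass formula for vector bundles.

## 1. Introduction

This paper determines the distribution of Frobenius classes in the family of all irreducible $\ell$-adic local systems of rank $n$ on a projective curve of genus $g\geq 2$ over $\mathbb F_q$, when $n$ or $g$ is large. By Lafforgue's theorem [L], this is the limit multiplicity problem for everywhere unramified cusp forms on $GL_n$ over function fields. The field $\mathbb F_q$ is not required to grow.

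For classical modular forms, Plancherel equidistribution is due to Sarnak [Sa], Serre [Se] and Conrey–Duke–Farmer [C-D-F]. It was extended to higher rank, in the level or weight aspect, by Finis–Lapid–Müller [F-L-M] and Shin–Templier [S-T]. Results in which the global field varies include [ABB+] and [G-L] for cocompact lattices of higher rank, and [F] and [Mat] for forms of $SL_2$. In all these works the rank is fixed.

Our family was counted by Drinfeld [Dr] for $n=2$ and by Yu [Yu] in general. That count is the trace of the identity on cusp forms. We need the traces of the other Hecke operators, with control uniform in $n$.

Theorem 5.2 gives these traces for Hecke operators of height up to $\varepsilon ng$, with a normalized error $q^{-\varepsilon ng}$, for all $n\ge n_0$. Here $\varepsilon$ and $n_0$ are absolute. Theorem 6.1 treats the remaining ranks as $g\to\infty$.

It follows that, on a fixed curve, the traces of $\mathrm{Frob}_x^k$ become independent complex Gaussians of variance $k/(1-q^{-k\deg x})$ as $n\to\infty$. This is an arithmetic counterpart of the results of Diaconis–Shahshahani [D-S] on random unitary matrices and of Magee [Mag] on random representations of surface groups. We also obtain the Keating–Snaith central limit law [Ke-Sn] for this family. For the zeros of the $L$-functions we verify the Katz–Sarnak prediction [K-S] only in a restricted range of frequencies.

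As in [ABB+], a trace is compared with a count of short loops. Here a loop is a rational endomorphism of a stable bundle having few poles. The main point is that, on a typical bundle, every such endomorphism differs from a scalar by one of rank at most $n/2$. To prove it we pair sections of the bundle with sections of its dual, and observe that a loop forces many relations among the pairings. The remaining loops are counted through their kernels and images by the Siegel formula, as the unstable bundles are counted in [H-N] and [D-R].

Section 2 fixes notation and records the mean value formulas. Section 3 compares the number of cusp forms with the number of stable bundles, using the formulas of Schiffmann, Mellit and Yu. Section 4 studies the loops. The two equidistribution theorems are proved in Sections 5 and 6, and Section 7 computes the limit laws.

## 2. Basic definitions and notations

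**The curve**

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $\mathbb F_q$, with function field $K$ and class number $h$. Write $X_k=X\otimes\mathbb F_{q^k}$, and $q_x=q^{\deg x}$ for a closed point $x$. The zeta function is
$$Z(u)=\frac{\prod_{i=1}^g(1-\alpha_iu)(1-q\alpha_i^{-1}u)}{(1-u)(1-qu)},\qquad |\alpha_i|=q^{1/2}.\tag{2.1}$$

Fix a line bundle $\mathcal O(1)$ of degree one. We trivialize line bundles at the generic point, so that all twists of a bundle $E$ have the same generic fibre $E_K$. Lengths of torsion sheaves are dimensions over $\mathbb F_q$. The Euler form is
$$\chi(A,B)=(1-g)\operatorname{rk}A\operatorname{rk}B+\operatorname{rk}A\deg B-\operatorname{rk}B\deg A.\tag{2.2}$$
The *mass* of a groupoid is the sum of $1/|\mathrm{Aut}|$ over its isomorphism classes.

In Sections 2–5 all implied constants are absolute, and "$n$ large" means that $n$ exceeds an absolute constant.

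**Local systems and the Plancherel measure**

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $\mathcal L_n$ be the finite set of Frobenius-fixed isomorphism classes of irreducible rank $n$ local systems on $X\otimes\overline{\mathbb F}_q$. Put $C_n(X)=|\mathcal L_n|$.

Each element of $\mathcal L_n$ descends to a Weil sheaf $\sigma$ on $X$ with unitary determinant, uniquely up to a twist by $\zeta^{\deg}$ with $|\zeta|=1$. By [L], these $\sigma$ correspond to the unitary unramified cuspidal representations of $GL_n$ that are fixed by no nontrivial twist of this kind. Moreover the eigenvalues of Frobenius at $x$ define a conjugacy class $\Theta_x(\sigma)$ in $U(n)$. The symbol $\mathbb E$ denotes the average over $\mathcal L_n$ and over $\zeta$.

A *test function* is an element $F$ of $\bigotimes_x\mathbb C[z_{x,1}^{\pm1},\dots,z_{x,n}^{\pm1}]^{S_n}$. Its value on the classes $\Theta_x(\sigma)$ is $F(\sigma)$, and $\|F\|$ is its supremum on $|z_{x,i}|=1$. It has *height at most $m$* if each of its monomials $\prod z_{x,i}^{a_{x,i}}$ satisfies, for both signs,
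$$\sum_{x,i}\deg x\cdot\max(\pm a_{x,i},0)\le m .$$
It is *balanced* if $\sum\deg x\cdot a_{x,i}=0$ for each monomial.

The Plancherel measure $\mathbf P_x$ is the probability measure on $|z_1|=\dots=|z_n|=1$ with density proportional to
$$\prod_{i\ne j}\frac{1-z_i/z_j}{1-q_x^{-1}z_i/z_j}.\tag{2.3}$$
Let $\mathbf P=\prod_x\mathbf P_x$.

The determinant of $\sigma$ is a character of $\operatorname{Pic}X$, and the limit law must respect this. We therefore define a probability measure $\mathbf P_X$ as follows. Choose a unitary character $\omega$ of $\operatorname{Pic}X$ by Haar measure. Then choose the $\Theta_x$ independently, by $\mathbf P_x$ conditioned on $\det\Theta_x=\omega(x)$.

**Hecke operators**

The Satake isomorphism attaches to $F$ a finitely supported function $f$ of the relative position $\lambda=(\lambda_{x,1}\ge\dots\ge\lambda_{x,n})_x$ of two bundles with the same generic fibre [Mac, Ch. V]. It is triangular for the dominance order. Hence, if $F$ has height at most $m$, so does every $z^\lambda$ with $f(\lambda)\ne0$.

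The Plancherel formula is $\sum_\lambda|f(\lambda)|^2\operatorname{vol}(\lambda)=\int|F|^2d\mathbf P$. The volume of the double coset is at least $\prod_xq_x^{\sum_{i<j}(\lambda_{x,i}-\lambda_{x,j})}$, so
$$|f(\lambda)|\le\|F\|\prod_xq_x^{-\frac12\sum_{i<j}(\lambda_{x,i}-\lambda_{x,j})}.\tag{2.4}$$
The values of $f$ at central elements are the Fourier coefficients of the conditional expectation of $F$ given the determinants. Therefore
$$\int F\,d\mathbf P_X=\sum_{c\in K^*/\mathbb F_q^*}f(c).\tag{2.5}$$
If the height is less than $n$, only $c=1$ contributes and this equals $\int F\,d\mathbf P$.

Let $\mathcal B$ be the set of isomorphism classes of bundles of rank $n$ and degree one, with the measure $1/|\mathrm{Aut}E|$. Let $e_E$ be the unit vector of $L^2(\mathcal B)$ supported at $E$. Let $\mathcal M\subset\mathcal B$ be the set of semistable bundles. These are geometrically stable, so $\operatorname{End}E=\mathbb F_q$ for $E\in\mathcal M$.

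A balanced $F$ defines a Hecke operator $T_F$ on $L^2(\mathcal B)$, with adjoint $T_{\overline F}$. For $E\in\mathcal M$,
$$\langle T_Fe_E,e_E\rangle=\sum_{\rho\in GL(E_K)/\mathbb F_q^*}f(\rho),\tag{2.6}$$
where $f(\rho)$ is the value of $f$ at the relative position of $E$ and $\rho E$.

For any $\rho\in\operatorname{End}(E_K)$, define the *pole length*
$$p(\rho)=\operatorname{length}E/(E\cap\rho^{-1}E).$$
It is subadditive under sums and products. It is unchanged by transposition and by adding an element of $\mathbb F_q$. If $F$ has height at most $m$, only terms with $p(\rho)\le m$ occur in (2.6).

Let $\mathcal S\subset\mathcal B$ consist of the bundles whose consecutive Harder–Narasimhan slopes differ by at most $2g-2$.

**Lemma 2.7.** *The cusp forms on $\mathcal B$ are supported on $\mathcal S$. They have an orthonormal basis $(\xi_\sigma)_{\sigma\in\mathcal L_n}$ with $T_F\xi_\sigma=F(\sigma)\xi_\sigma$ for all balanced $F$.*

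**Proof.** A cusp form sums to zero over $\operatorname{Ext}^1(E_2,E_1)$ for any two nonzero bundles $E_1,E_2$. At a slope gap larger than $2g-2$ this group vanishes, which proves the first statement.

By multiplicity one, the cusp forms on bundles of all degrees, taken modulo $\otimes\,\mathcal O(1)$, have an orthogonal basis of Hecke eigenforms. The $n$-th roots of unity act by multiplication by $\zeta^{\deg}$ and permute the eigenlines. The forms on $\mathcal B$ make up the isotypic part for the character $\zeta\mapsto\zeta$. Each free orbit contributes one dimension to it, and the free orbits are indexed by $\mathcal L_n$.

An eigenform with stabilizer of order $r>1$ is supported in one class of degrees modulo $r$. Its first Whittaker coefficient is nonzero and lies in degree $n(n-1)(g-1)$. So that class is zero, and the orbit contributes nothing. $\square$

**The Siegel formula**

The mass of the bundles of rank $r$ and given degree is ([H-N], [D-R])
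$$v_r=\frac q{q-1}\,q^{(g-1)r^2}b_r,\qquad b_r=q^{-g}h\prod_{i=2}^rZ(q^{-i}).\tag{2.8}$$
By (2.1), $b_r=q^{O(g)}$ for $1\le r\le\infty$. Put $D_n=(q-1)v_n$.

**Lemma 2.9.** *(a) A bundle of rank $r$ has at most $q^{ri+O(g)}$ subsheaves of colength $i$.*

*(b) Fix a coherent sheaf $Q$. The injections $Q\to E$, with $E$ coherent of rank $n$ and given degree, have mass at most $q^{(g-1)n^2+\chi(Q,E)+O(g)}$. If $\operatorname{rk}Q<n$, the mass is exactly $v_n(b_\infty/b_n)q^{\chi(Q,E)}$.*

*(c) The pairs consisting of $E\in\mathcal B$ and a subbundle of rank $r$ and degree $s$ have mass $v_rv_{n-r}\,q^{r(n-r)(g-1)+r-ns}$.*

**Proof.** The coefficient of $u^i$ in $Z(u)$ is at most $q^{i+O(g)}$. The generating function in (a) is $Z(u)Z(qu)\cdots Z(q^{r-1}u)$. Bounding the coefficients of the last factor and evaluating the others at $q^{-r}$ gives (a).

The masses of torsion sheaves have the Cohen–Lenstra generating function $\prod_{i\ge1}Z(q^{-i}u)$. By the same argument they are at most $q^{O(g)}$. Splitting off the torsion, we find that the coherent sheaves of rank $r\ge1$ and given degree have mass $v_rb_\infty/b_r$. Finally, the extensions of a fixed $G$ by a fixed $Q$ have mass $q^{-\chi(G,Q)}$. Summing over $G$ gives (b), and summing over bundles $G$ and $Q$ gives (c). $\square$

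## 3. The number of cusp forms

We use two exact formulas. Let $A_n(X)$ be the number of absolutely indecomposable bundles of rank $n$ and given degree. For a box of a partition, $a$ and $l$ denote its arm and leg lengths.

**Theorem 3.1** (Schiffmann [Sc], Mellit [Me]). *Put*
$$w_\lambda=\prod_{\square\in\lambda}\frac{\prod_{i=1}^g(q^a-\alpha_i^{-1}z^{l+1})(q^{a+1}-\alpha_iz^l)}{(q^a-z^{l+1})(q^{a+1}-z^l)},$$
$$\sum_nH_n(z)T^n=(q-1)(1-z)\operatorname{Log}\sum_\lambda w_\lambda T^{|\lambda|},$$
*where $\operatorname{Log}$ is the plethystic logarithm in $q,z,\alpha_i,T$. Then $H_n$ is a Laurent polynomial in $z$, and $A_n(X)=H_n(1)$ in every degree.*

**Theorem 3.2** (Yu [Yu]). *Put $\Psi_l(z)=\sum_{m,k\ge1}\frac mkC_m(X_{kl})z^{mkl}$. Then*
$$A_n(X)=\frac1{n(2g-2)}\sum_{l\mid n}\mu(l)\sum_{\sum ja_j=n}\frac1{\sum_ja_j}\prod_j[z^{a_j}]\exp\Big(\frac{(2g-2)S_j}{l}\Psi_l(z)\Big),$$
*where the $a_j$ are nonnegative integers and $S_j=\sum_ia_i\min(i,j)$.*

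**Proposition 3.3.** *For $n$ large, each of $|\mathcal M|$, $|\mathcal S|$ and $C_n(X)$ equals $D_n(1+O(q^{-ng/3}))$.*

**Proof.** An unstable bundle has a proper subbundle of degree $s\ge1$. So Lemma 2.9(c) gives the statement for $\mathcal M$.

If $t$ positive integers have sum $n$, their squares have sum at most $n^2-(t-1)n$. All the error terms below will therefore be bounded by
$$\sum_{t=2}^n(nq^g)^{O(t)}q^{(g-1)(n^2-(t-1)n)}.\tag{3.4}$$
This is $O(D_nq^{-ng/3})$ for $n$ large, and at most $q^{(g-1)n^2+O(g)}$ for every $n$.

*Step 1.* Take $|z|=2^{\pm1/(2n)}$. Along a row of length $r$, the arm takes each value $0,\dots,r-1$ once. The only small denominator is $1-z^{l+1}$, and its modulus is at least $1/(4n)$. Hence the row contributes at most $nq^{(g-1)r^2+O(g)}$ to $|w_\lambda|$.

Expand the logarithm. Each term is a product of $w_\lambda$'s with all variables raised to some power $k$. Let $t$ be $k$ times the total number of rows. There are $n^{O(t)}$ terms for each $t$, and the only one with $t=1$ is $w_{(n)}$. Thus $H_n(z)-(q-1)(1-z)w_{(n)}$ is bounded by (3.4) on both circles.

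This function is holomorphic between the circles, so the bound holds at $z=1$. There $(q-1)(1-z)w_{(n)}$ equals $h\prod_{a=1}^{n-1}Z(q^a)$, which is $D_n$ by the functional equation. So $|A_n(X)-D_n|$ is bounded by (3.4). In particular, for all $m$ and $k$,
$$A_m(X_k)\le q^{k((g-1)m^2+O(g))}.\tag{3.5}$$

*Step 2.* A bundle in $\mathcal S$ has all its slopes in $[-2gn,2gn]$. It is a direct sum of direct images of absolutely indecomposable bundles, of ranks $m_i$ on curves $X_{k_i}$. Put $t=\sum k_i$. There are at most $A_n(X)$ bundles with $t=1$, and by (3.5) the number of the others is bounded by (3.4).

Since $\mathcal M\subset\mathcal S$, the statement for $\mathcal S$ follows. By Lemma 2.7, the bound (3.5) now holds for $C_m(X_k)$ too.

*Step 3.* Expand Theorem 3.2. The terms are multiples of products $\prod_iC_{m_i}(X_{k_il})$ with $\sum j_ik_ilm_i=n$. Put $t=\sum j_ik_il$. The term with $t=1$ is $C_n(X)$. For given $t$, both the number of terms and their coefficients are at most $(ng)^{O(t)}$. So $|A_n(X)-C_n(X)|$ is bounded by (3.4). $\square$

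## 4. The rational endomorphisms of a typical bundle

We choose first a large absolute constant $g_0$, then a small absolute constant $\theta>0$, and finally take $n$ large. Put $j=\lceil\theta ng\rceil$. Call $\rho\in\operatorname{End}(E_K)$ *exceptional* if
$$p(\rho)\le j\quad\text{and}\quad\operatorname{rk}(\rho-c)>n/2\ \text{ for all }c\in K.$$
The transpose $\rho^t$ is then exceptional for $E^\vee$.

**Proposition 4.1.** *All but a proportion $O(q^{-\theta ng/2})$ of the bundles $E\in\mathcal M$ have the following properties.*

*(i) For $0<r<n$ and $-ng\le s\le0$, the bundle $E$ has at most $q^{\,r-ns-r(n-r)(g-1)/2}$ subbundles of rank $r$ and degree $s$.*

*(ii) $E$ has no exceptional endomorphism.*

Property (i) follows from Lemma 2.9(c) and Markov's inequality. Likewise, by Lemma 2.9(b) with $Q$ a line bundle, both $V=E$ and $V=E^\vee$ satisfy
$$h^0(V(g-1))\le j,\qquad h^0(V(g))\le n+j\tag{4.2}$$
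outside a proportion $q^{-j+O(g)}$. Property (ii) is then given by Lemmas 4.4 and 4.6 below.

**Large genus**

**Lemma 4.3.** *Let $L=\mathcal O(g-1)(D)$ with $D$ effective of degree $t>0$. For any bundle $V$, the sections of $V\otimes L$ span a subspace of $V_K$ of codimension at most $(h^0(V(g-1))-\deg V)/t$.*

**Proof.** Let $G\subset V$ be the subbundle that they span. Then
$$\deg V+t\operatorname{rk}V\le h^0(V\otimes L)=h^0(G\otimes L)\le h^0(V(g-1))+t\operatorname{rk}G.\qquad\square$$

The next proof uses a mean value over sections of a bundle and of its dual together. For lattices, formulas of this kind appear in [St-So].

**Lemma 4.4.** *For $g\ge g_0$, at most $D_nq^{-n^2g/200}$ bundles in $\mathcal M$ satisfy (4.2) and have an exceptional endomorphism.*

**Proof.** By the Weil bound, $X$ has a closed point of degree $O(\log g)$. So we may fix $L$ as in Lemma 4.3 with $g/400\le t\le g/200$. Let $\rho$ be exceptional, and put $H=H^0((E\cap\rho^{-1}E)\otimes L)$. By Lemma 4.3, the $K$-span $W$ of $H$ has dimension at least $9n/10$.

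Put $k=\lfloor n/10\rfloor$. We choose $s_1,\dots,s_k\in H$ successively so that all the vectors $s_i,\rho s_i$ are independent over $K$. Suppose that this process stops early, with span $Y$ of dimension at most $n/5$. Then the quadratic map $s\mapsto s\wedge\rho s\in\Lambda^2(E_K/Y)$ vanishes on $H$. So does its polarization, and hence the map vanishes on $W$.

On a complement $W_1$ of $W\cap Y$ in $W$, it follows that $\rho\equiv c\pmod Y$ for a single $c\in K$. Thus $\dim\ker(\rho-c)\ge\dim W_1-\dim Y\ge n/2$, a contradiction.

Choose $s'_1,\dots,s'_k$ in the same way for $\rho^t$. With $A=(L^{-1})^{\oplus2k}$, we obtain injections $\phi:A\to E$ and $\psi:A\to E^\vee$. The matrix $M=\psi^\vee\phi:A\to A^\vee$ has entries in $H^0(L^2)$, which has dimension $w=g-1+2t$. The entries satisfy the $k^2$ relations
$$\langle\rho s_a,s'_b\rangle=\langle s_a,\rho^ts'_b\rangle.$$
So there are at most $q^{3k^2w}$ possibilities for $M$.

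Fix $M$. We bound the mass of the triples $(E,\phi,\psi)$. Let $I\subset A^\vee$ be the image of $\psi^\vee$, of colength $i$, and let $N$ be its kernel. Given $I$, a triple amounts to the following data:

- an injection $\ker M\to N$;
- an extension of $I$ by $N$, together with an identification of its restriction to $M(A)$ with the pushout of $0\to\ker M\to A\to M(A)\to0$.

Restriction of extensions is surjective because $\operatorname{Ext}^2=0$. The second item therefore has mass $q^{\chi(M(A),N)-\chi(I,N)}$. By Lemma 2.9(b), the total mass for this $I$ is at most $q^{\chi(A,N)-\chi(E,N)+O(g)}$. By (2.2),
$$\chi(A,N)-\chi(E,N)=(g-1)n^2+4knt-4k^2w-(n-2k)i.$$
There are at most $q^{2ki+O(g)}$ choices of $I$, so the sum over $i$ converges. Summing over $M$, we get at most $D_nq^{4knt-k^2w+O(g)}$ bundles. Since $k\ge n/11$ and $w\ge g$, the lemma follows. $\square$

**Bounded genus**

Now let $g<g_0$. The relations just used are too few here, and we must use almost all sections of $E(g)$. Call a closed point *small* if its degree is at most $6/\theta$. Small points exist by the Weil bound.

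**Lemma 4.5.** *For all but $D_nq^{-j^2/2}$ bundles $E\in\mathcal M$, the following holds for $V=E$ and $V=E^\vee$. Any $n-1$ sections of $V(g)$ that are independent over $\mathbb F_q$ span a subspace of codimension at most $j$ in the fibre at every small point.*

**Proof.** Suppose that $\phi:\mathcal O(-g)^{n-1}\to V$ fails this at $x$. Let its image $Q$ have rank $n-\delta$ and degree $-g(n-\delta)+s$. Stability gives $0\le s\le gn$.

The kernel, twisted by $\mathcal O(g)$, is a subbundle of $\mathcal O^{n-1}$ of rank $r=\delta-1$ and degree $-s$. It projects onto a subsheaf of colength $s$ in some coordinate summand $\mathcal O^r$. Each remaining coordinate lies in a space of dimension at most $r+s$. By Lemma 2.9(a), there are at most $q^{(n-1)s+r(n-\delta)+O(n)}$ possible kernels.

If $\delta\ge j$, put $V_1=V$ and $i=0$. If $\delta<j$, choose $V_1\supset Q$ with $V/V_1\cong\kappa(x)^j$, and put $i=j\deg x$. In both cases, given $x$ and $V_1$, there are at most $4q^{i(n-j)}$ choices for $V$. Moreover
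$$\chi(Q,V_1)\le(n-\delta)(n+1-i)-ns.$$

Each failing bundle carries at least $|GL_{n-1}(\mathbb F_q)|\ge q^{(n-1)^2}/4$ such maps $\phi$. By Lemma 2.9(b), the number of failing bundles with given $x,\delta,s$ is at most
$$D_n\,q^{-\delta^2-i(j-\delta)+O(n)}\le D_n\,q^{-3j^2/4+O(n)}.$$
Summing over $x$, $\delta$ and $s$ proves the lemma. $\square$

We now encode a bundle by a Kronecker module, a device familiar from the construction of moduli spaces in [A-K].

**Lemma 4.6.** *At most $D_nq^{-n^2/7}$ bundles in $\mathcal M$ satisfy (4.2) and the conclusion of Lemma 4.5 and have an exceptional endomorphism.*

**Proof.** The implied constants in this proof do not depend on $\theta$. Put $a=n-j$.

Since $h^0(E(g))\geq n-1$, Lemma 4.5 provides $a$ sections of $E(g)$ that are independent over $K$ and have corank at most $2j$ at each small point. Let $U$ be their $\mathbb F_q$-span. As $E(2g+1)$ is globally generated, they extend to an injection
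$$\phi:A=\mathcal O(-g)^a\oplus\mathcal O(-2g-1)^j\longrightarrow E.$$
Choose $U'$ and $\psi:A\to E^\vee$ in the same way. Put $M=\psi^\vee\phi$ and $I=\psi^\vee(E)$. Then $M(A)\subset I\subset A^\vee$ and $I\cong E$.

*The number of $I$.* The cokernel of $M$ has length at most $6gn$. It needs at most $4j$ generators at a small point, and by its length at most $j$ at any other point. So it is a quotient of $\mathcal O^{4j}$. By Lemma 2.9(a), each such $M$ admits at most $q^{O(jn)}$ sheaves $I$.

*The number of $M$.* Let $\rho$ be exceptional. By (4.2), $U$ has codimension at most $2j$ in $H^0(E(g))$. Since $p(\rho)\le j$, there is a subspace $U_0\subset U$ of codimension $3j$ with $\rho U_0\subset U$. Extend $\rho|_{U_0}$ to $R\in\operatorname{End}U$. Define $U'_0$ and $R'$ in the same way from $\rho^t$.

The upper left block of $M$ is a bilinear map $B:U\times U'\to H^0(\mathcal O(2g))\cong\mathbb F_q^{g+1}$. It satisfies
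$$B(Rs,s')=B(s,R's')\qquad(s\in U_0,\ s'\in U'_0).\tag{4.7}$$

An eigenspace of $R$ for an eigenvalue in $\mathbb F_q$ has dimension at most $n/2+3j$, because $\rho$ is exceptional. Any other eigenspace over $\overline{\mathbb F}_q$ has dimension at most $a/2$, by Galois conjugacy. So all eigenspaces have dimension at most $2a/3$. If $z,z'$ are the dimensions of the centralizers of $R,R'$, it follows that $z\le2a^2/3$, while $z'\le a^2$.

We use three consequences of the rational canonical form:

- there are at most $q^{O(n)}$ conjugacy classes of $a\times a$ matrices;
- the class of $R$ has at most $q^{a^2-z+O(n)}$ elements;
- the scalar bilinear forms satisfying (4.7) on all of $U\times U'$ form a space of dimension at most $(z+z')/2$.

Imposing (4.7) only on $U_0\times U_0'$ adds at most $6ja$ to this dimension. The subspaces $U_0,U'_0$ and the other blocks of $M$ account for $q^{O(jn)}$ choices. Since
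$$2a^2-z-z'+\tfrac{g+1}2(z+z')\le(g+1)a^2-\tfrac16a^2,$$
there are at most $q^{(g+1)a^2-a^2/6+O(jn)}$ possible pairs $(M,I)$.

*Conclusion.* The pair $(M,I)$ determines $(E,\phi,\psi)$ up to isomorphism. By changing the bases of $U$ and $U'$, each $E$ yields at least $|GL_a(\mathbb F_q)|^2/(q-1)$ such pairs. Hence there are at most $q^{(g-1)a^2-a^2/6+O(jn)}$ bundles $E$. This suffices when $\theta$ is small. $\square$

This completes the proof of Proposition 4.1.

**Endomorphisms of smaller rank**

**Lemma 4.8.** *Let $E\in\mathcal M$ have property (i). For $0<r<n$ and $p\le ng$, the number of $\nu\in\operatorname{End}(E_K)$ of rank $r$ and pole length $p$ is at most*
$$p^2q^{\,np+2rp-r(n-r)(g-1)+O(g)}.$$

**Proof.** Let $N$ and $S$ be the subbundles defined by the kernel and image of $\nu$. By stability, their degrees $s'$ and $s$ are at most zero. The map $\nu$ induces an injection $Q'\to S$, where $Q'$ has colength $p$ in $Q=E/N$. Therefore
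$$-s-s'\le p-1.\tag{4.9}$$
By (i), there are at most $p^2q^{np-r(n-r)(g-1)}$ pairs $(N,S)$. For each pair there are at most $q^{rp+O(g)}$ choices of $Q'$. Finally $\operatorname{Hom}(Q,S)=0$, because $E$ is simple. Hence $\dim\operatorname{Hom}(Q',S)\le\dim\operatorname{Ext}^1(Q/Q',S)=rp$. $\square$

## 5. The equidistribution theorem

The following lemma lets us avoid all estimates for Eisenstein series.

**Lemma 5.1.** *Let $\Omega\subset\mathcal M$ and $0<\delta\le1/2$, and suppose that $|\Omega|$ and $C_n(X)$ are at least $(1-\delta)|\mathcal S|$. Suppose also that*
$$\Big|\langle T_Ge_E,e_E\rangle-\int G\,d\mathbf P_X\Big|\le\delta\|G\|$$
*for all $E\in\Omega$ and all balanced $G$ of height at most $2m$. Then every $F$ of height at most $m$ satisfies*
$$\mathbb E\,F(\sigma)=\int F\,d\mathbf P_X+O(\delta^{1/2}\|F\|).$$

**Proof.** Both averages are invariant under $z_{x,i}\mapsto\zeta^{\deg x}z_{x,i}$. Averaging over $\zeta$, we may assume that $F$ is balanced.

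Let $P$ be the orthogonal projection onto the cusp forms. By Lemma 2.7 and the bound $|F(\sigma)|\le\|F\|$,
$$\sum_{\sigma\in\mathcal L_n} F(\sigma)=\sum_{E\in\mathcal S}\langle T_FPe_E,e_E\rangle=\sum_{E\in\Omega}\langle T_FPe_E,e_E\rangle+O(\delta|\mathcal S|\,\|F\|).$$
Removing $P$ changes the last sum by $\sum_{E\in\Omega}\langle(1-P)e_E,T_F^*e_E\rangle$. Now
$$\sum_{E\in\Omega}\|(1-P)e_E\|^2\le|\mathcal S|-C_n(X)\le\delta|\mathcal S|.$$
The hypothesis for $G=|F|^2$ gives $\|T_F^*e_E\|^2\le2\|F\|^2$. By Cauchy–Schwarz, the change is $O(\delta^{1/2}|\mathcal S|\,\|F\|)$. It remains to apply the hypothesis to $G=F$. $\square$

**Theorem 5.2.** *There are absolute constants $0<\varepsilon<1/2$ and $n_0$ with the following property. For every $q$, every curve $X$ of genus $g\ge2$ over $\mathbb F_q$, every $n\ge n_0$, and every test function $F$ of height at most $\varepsilon ng$,*
$$\Big|\mathbb E\,F(\sigma)-\int F\,d\mathbf P_X\Big|\le q^{-\varepsilon ng}\,\|F\|.$$

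**Proof.** Take $\varepsilon=\theta/7$, and let $\Omega$ be the set of bundles with properties (i) and (ii). Let $E\in\Omega$, and let $G$ be balanced of height at most $m=2\varepsilon ng$, with associated function $f$. We estimate (2.6).

By (2.5), the scalars contribute $\int G\,d\mathbf P_X$. By (ii), every other $\rho$ that contributes has the form
$$\rho=c(1+\nu),\qquad c\in K^*,\qquad 1\le r=\operatorname{rk}\nu\le n/2.$$
Since $\rho$ acts by $c$ on a subbundle of rank at least $n/2$, the polar divisor of $c$ has degree at most $2m/n$. So there are at most $q^{O(g)}$ choices for $c$ modulo $\mathbb F_q^*$, and $p=p(\nu)\le3m\le\theta ng$.

The kernel of $\nu$ defines a common subbundle of $E$ and $(1+\nu)E$. Hence their relative position has at most $r$ positive and at most $r$ negative entries at each point. The two bundles have equal degree, so the positive and the negative entries each have total length $p$. The bound (2.4) is unchanged by scalars, and it gives
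$$|f(\rho)|\le\|G\|\,q^{-p(n-2r)}.$$

By Lemma 4.8, the nonscalar terms contribute at most
$$\|G\|\sum_{1\le r\le n/2}\ \sum_{p\le\theta ng}p^2q^{\,4rp-r(n-r)(g-1)+O(g)}\le q^{-ng/10}\|G\|.$$
Here we used $(n-r)(g-1)\ge ng/4$ and $\theta\le1/32$.

By Propositions 3.3 and 4.1, Lemma 5.1 applies with $\delta=O(q^{-\theta ng/2})$. This proves the theorem. $\square$

## 6. The case of bounded rank

**Theorem 6.1.** *Fix $q$ and $m$. As $n+g\to\infty$ with $n,g\ge2$,*
$$\mathbb E\,F(\sigma)=\int F\,d\mathbf P_X+o(\|F\|),$$
*uniformly in the curve and in the test functions $F$ of height at most $m$.*

**Proof.** By Theorem 5.2, we may fix $n$ and let $g\to\infty$. Implied constants may now depend on $q,n,m$.

*Step 1: the size of $b_r$.* Suppose that, for each $d$, the number of closed points of degree $d$ divided by $g$ tends to $\beta_d$. The generalized Drinfeld–Vlăduţ inequality and Brauer–Siegel theorem [T-V] state that
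$$\sum_d\frac{d\beta_d}{q^{d/2}-1}\le1,\qquad \frac1g\log\frac h{q^g}\longrightarrow-\sum_d\beta_d\log(1-q^{-d}).$$
Together with the Euler products for $Z(q^{-i})$, this shows that the limit of $g^{-1}\log b_r$ lies between $0$ and $\sum_d\beta_d\,\varphi(q^d)$, where $\varphi(u)=-\sum_{i\ge1}\log(1-u^{-i})$.

We have $(\sqrt u-1)\varphi(u)\le\frac34\log u$ for all integers $u\ge2$. For $u=2$ use $\varphi(2)<1.25$, and for $u\ge3$ use $\varphi(u)\le u/(u-1)^2$. Passing to subsequences, we conclude that for large $g$
$$q^{-o(g)}\le b_r\le q^{4g/5}.\tag{6.2}$$
By Lemma 2.9(c) and $b_{n-r}\le b_n$, the bundles with a proper nonzero subbundle of degree at least $-O(1)$ have mass $O(v_nq^{-g/5})$. In particular $|\mathcal M|\sim D_n$.

*Step 2: the counts.* We repeat the proof of Proposition 3.3, using a small fixed circle $|z-1|=\eta$ in its first step. On this circle the denominators are bounded away from zero. Each factor of a numerator is $1+O(\eta)$ times its value at $z=1$, and at $z=1$ the numerators along a row of length $r$ multiply to $O(v_r)$.

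Apply (6.2) to $X$ and to the $X_k$, and use induction on the rank. In all three steps, the terms with a given $t\ge2$ are at most
$$O_\eta(1)\,g^{O(1)}q^{(g-1)(n^2-(t-1)n)+(4/5+O(\eta))gt}.$$
Since $(t-1)n-4t/5\ge2/5$, we obtain $|\mathcal S|\sim C_n(X)\sim D_n$.

*Step 3: the loops.* By (2.5), (2.6) and Lemma 5.1, it suffices to show that only $o(D_n)$ bundles $E\in\mathcal M$ have a nonscalar $\rho$ with $p(\rho)\le2m$.

The coefficients of the characteristic polynomial of $\rho$ have poles bounded by an effective divisor $D$ of degree at most $2m$. By Gauss's lemma, so do the coefficients of its monic factors. There are at most $g^{O(1)}$ possibilities for $D$ and for these polynomials.

Suppose that $K[\rho]$ is not a field. Then some irreducible factor, evaluated at $\rho$, gives a nonzero singular endomorphism of bounded pole length. By (4.9), which uses only stability, its kernel has degree at least $-O(1)$. Step 1 disposes of these bundles.

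Suppose that $K[\rho]$ is a field of degree $e\ge2$, and put $k=n/e$. Set
$$\mathcal R=\bigoplus_{0\le i<e}\mathcal O(-iD)\rho^i,\qquad E^\sharp=\mathcal R\cdot E.$$
Then $E$ has bounded colength in $E^\sharp$, so each $E^\sharp$ arises from at most $g^{O(1)}$ bundles $E$. We count the $E^\sharp$ in two cases.

(a) *The minimal polynomial has constant coefficients.* Take $D=0$. Then $E^\sharp$ is the direct image of a rank $k$ bundle on $X_e$ of bounded degree. Its automorphism group is bounded, because $\dim\operatorname{Hom}(E,E^\sharp)=O(1)$. By (2.8) and (6.2), there are $O(q^{g(n^2/e+4e/5)})$ such bundles. This is negligible, since $n^2/e+4e/5<n^2$ for $2\le e\le n$.

(b) *Some coefficient is nonconstant.* Then $X$ has a finite map of bounded degree to $\mathbb P^1$. So does $\Gamma=\operatorname{Spec}\mathcal R$, which is a curve in the total space of $\mathcal O(D)$. Their zeta functions are therefore bounded on $(0,1/q)$ by a fixed power of that of $\mathbb P^1$. In particular $b_\infty/b_n=O(1)$.

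Fix a small $\eta>0$, and take $L$ as in Lemma 4.3 with $\eta g\le t\le2\eta g$. By Lemma 2.9(b), we may assume that $h^0(E^\vee(g-1))\le t/2$. Lemma 4.3 then shows that the maps $E^\sharp\to L$ span $E_K^\vee$. Choose $k$ of them that form a $K[\rho]$-basis. By adjunction they embed $E^\sharp$ as an $\mathcal R$-submodule of $(\mathcal R^\vee\otimes L)^k$, of colength $n(g-1+t)+O(1)$. Here $\mathcal R^\vee=\mathcal Hom_{\mathcal O_X}(\mathcal R,\mathcal O_X)$ is invertible over $\mathcal R$, because $\mathcal R$ is locally generated by one element.

The submodules of finite colength in $\mathbb F_Q[[y_1,y_2]]^k$ have generating function $\prod_{a\ge1}\prod_{i=1}^k(1-Q^{ka-i}u^a)^{-1}$ [Yo]. Hence our submodules are bounded in number by the coefficients of
$$\prod_{a\ge1}\prod_{i=1}^kZ_\Gamma(q^{ka-i}u^a).$$
At $u=q^{-k-\eta}$ this product is $O_\eta(1)$. So there are $O_\eta(q^{(k+\eta)n(1+2\eta)g})$ choices for $E^\sharp$. Since $k\le n/2$, this is negligible too. $\square$

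## 7. Sample calculations

We now fix $X$ and let $n\to\infty$. Implied constants may depend on $X$. A complex Gaussian is understood to be centred and rotation invariant, and its variance is the mean of its squared modulus.

**Traces of Frobenius**

**Corollary 7.1.** *The random variables $\operatorname{tr}\Theta_x(\sigma)^k$, for all closed points $x$ and all $k\ge1$, converge jointly in moments and in distribution to independent complex Gaussians of variances $k/(1-q_x^{-k})$.*

**Proof.** By Theorem 5.2 and the remark after (2.5), we may compute with $\mathbf P$. Put $t=q_x^{-1}$. Substituting the stated Gaussians for the power sums gives the Hall–Littlewood scalar product on symmetric functions [Mac, III.4].

The Hall–Littlewood polynomials $P_\lambda$ are orthogonal both for this product and for $\mathbf P_x$. If $\lambda$ has $l\le n$ parts, the formula for the volume of a double coset [Mac, V.2–3] shows that the squared norm for $\mathbf P_x$ is the Gaussian one multiplied by
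$$\prod_{i=n-l+1}^n(1-t^i).\tag{7.2}$$
This tends to one, so all mixed moments converge. Gaussians are determined by their moments. $\square$

**Zeros and central values**

By [D] and [L], for $n\ge2$ we have $L(u,\sigma)=\det(1-q^{1/2}u\Phi_\sigma)$ with $\Phi_\sigma\in U(N)$ and $N=n(2g-2)$. The trace formula reads
$$\operatorname{tr}\Phi_\sigma^k=-q^{-k/2}\sum_{\deg x\mid k}\deg x\cdot\operatorname{tr}\Theta_x(\sigma)^{k/\deg x}.\tag{7.3}$$

**Corollary 7.4.** *Let $Y_1,Y_2,\dots$ be independent complex Gaussians with variances*
$$k\,\frac{|X(\mathbb F_{q^k})|}{q^k-1}.$$
*For a bounded number of indices with $\sum k_i\le\varepsilon n$ and $\sum l_i\le\varepsilon n$,*
$$\mathbb E\prod_i\operatorname{tr}\Phi_\sigma^{k_i}\prod_i\overline{\operatorname{tr}\Phi_\sigma^{l_i}}=\mathbb E\prod_iY_{k_i}\prod_i\overline{Y_{l_i}}+O(q^{-\varepsilon n/2}).$$

**Proof.** By (7.3), the product is a test function of height at most $\varepsilon n$ and norm at most $n^{O(1)}q^{\varepsilon n}$. Theorem 5.2 replaces $\mathbb E$ by $\mathbf P$, with error $n^{O(1)}q^{-\varepsilon n}$. By (7.2) and Cauchy–Schwarz, replacing $\mathbf P$ by the Gaussian law costs at most $n^{O(1)}q^{-(1-\varepsilon)n}$.

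Under the Gaussian law, the sums (7.3) for different $k$ involve disjoint sets of variables. Their variances are
$$q^{-k}\sum_{\deg x\mid k}\frac{k\deg x}{1-q^{-k}}=k\,\frac{|X(\mathbb F_{q^k})|}{q^k-1}.\qquad\square$$

In particular, $\mathbb E|\operatorname{tr}\Phi_\sigma^k|^2=k(1+O(q^{-k/2}))$ for $k\le\varepsilon n$. In this range of frequencies, this is the pair correlation law of the unitary group.

Define $\log L(q^{-1/2},\sigma)$ as the sum of the principal values of $\log(1-\gamma)$ over the eigenvalues $\gamma$ of $\Phi_\sigma$. It is defined for all but finitely many twists.

**Corollary 7.5.** *The random variable $\log L(q^{-1/2},\sigma)/\sqrt{\log n}$ converges in distribution to a complex Gaussian of variance one.*

**Proof.** Because of the average over twists, the series $-\sum_k\operatorname{tr}\Phi_\sigma^k/k$ has orthogonal terms and converges in $L^2$ to the logarithm.

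By Corollary 7.4, each fixed moment of the part with $k\le n/\log n$ agrees, up to $o(1)$, with that of a Gaussian of variance $(1+o(1))\log n$. Put $J=\lfloor\varepsilon n\rfloor$. The part with $n/\log n<k\le J$ has variance $O(\log\log n)$.

For the tail, positivity of the Fejér kernel gives, for every $k_0$,
$$\sum_{|k|<J}\Big(1-\frac{|k|}J\Big)|\operatorname{tr}\Phi_\sigma^{k_0+k}|^2\le\sum_{|k|<J}\Big(1-\frac{|k|}J\Big)|\operatorname{tr}\Phi_\sigma^{k}|^2.$$
The right side has mean $O(n^2)$. Summing over blocks of length $J$, we find that the part with $k>J$ has variance $O(1)$. $\square$
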